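# Matrix discrepancy at the free edge: sharp constants for Kadison–Singer, Bilu–Linial and spectral sparsification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Hermitian matrices can be signed so that the norm of their sum is at most the norm of the corresponding free semicircular sum, plus a lower-order error with no logarithm of the dimension. This holds in the Kadison–Singer regime (small matrices of low rank) and in the Matrix Spencer regime (many more matrices than dimensions). It has three consequences. Every graph of maximum degree $d$ has a signing of norm $(2+o(1))\sqrt d$. The asymptotically optimal constant in Weaver's theorem is $2$. Every weighted graph has a spectral sparsifier with $(2+o(1))n/\varepsilon^2$ edges, which closes the factor-two gap in the "twice-Ramanujan" theorem of Batson, Spielman and Srivastava.

## 1. Results

Let $A_0,\dots,A_n$ be Hermitian $m\times m$ matrices and let $x\in[-1,1]^n$. We want to round $x$ to signs $\chi\in\{\pm1\}^n$; the usual signing problem is $x=0$. For free standard semicircular elements $s_i$, put
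$$X_{\rm free}=A_0\otimes1+\sum_i\sqrt{1-x_i^2}\,A_i\otimes s_i .$$
Lehner's formula [L] states that
$$\lambda_{\max}(X_{\rm free})=\inf_{Z\succ0}\lambda_{\max}\Big(A_0+Z^{-1}+\sum_i(1-x_i^2)A_iZA_i\Big).\tag{1}$$
With $|A|=(A^2)^{1/2}$ and $\|A\|_1=\operatorname{Tr}|A|$, define
$$\sigma^2=\Big\|\sum_i(1-x_i^2)A_i^2\Big\|,\qquad \nu^2=\Big\|\sum_i(1-x_i^2)\|A_i\|_1|A_i|\Big\|,\qquad \rho=\max_{i\ge1}\|A_i\|_1 .$$
Always $\sigma\le\nu$, with equality for rank-one matrices. If $A_0=0$, then $\|X_{\rm free}\|\le2\sigma$.

Random signs achieve $\|X_{\rm free}\|$ up to errors containing powers of $\log m$ [BBvH, BvH]. The Kadison–Singer theorem [MSS2] and the Matrix Spencer theorem [AS, K1] remove the logarithms, but lose a constant factor. Kathuria [K1, K2] proves both using (1) as a potential. We show that the leading constant need not be lost. Throughout, $C$ denotes an absolute constant.

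**Theorem 1 (dimension-free).** For every $Z\succ0$ and $0<\theta\le1$ there are signs with
$$\sum_i(\chi_i-x_i)A_i\preceq Z^{-1}+\sum_i(1-x_i^2)\Big(A_iZA_i+\theta\operatorname{Tr}(|A_i|Z)\,|A_i|\Big)+\frac{C\rho}{\theta^3}I.\tag{2}$$
Consequently each of the following bounds is attained by some signs, the second assuming $\sigma>0$:
$$\Big\|A_0+\sum_i(\chi_i-x_i)A_i\Big\|\le\|X_{\rm free}\|+C\big(\nu^{6/7}\rho^{1/7}+\rho\big),\tag{3}$$
$$\Big\|\sum_i(\chi_i-x_i)A_i\Big\|\le2\sigma+C\big((\nu^2/\sigma)^{3/4}\rho^{1/4}+\rho\big).\tag{4}$$

**Theorem 2 (arbitrary rank).** Let $x=0$. For every $0<\varepsilon\le1$ there are signs with
$$\Big\|A_0+\sum_i\chi_iA_i\Big\|\le(1+\varepsilon)\|X_{\rm free}\|+C\varepsilon^{-4}\sqrt m\,\max_{i\ge1}\|A_i\| .$$
In particular, $n$ contractions of order $m=o(n)$ have discrepancy at most $(2+o(1))\sqrt n$.

**Corollary 3 (Weaver's problem).** If $\sum_iv_iv_i^*=I$ and $|v_i|^2\le\varepsilon\le1$, then some signs satisfy $\|\sum_i\chi_iv_iv_i^*\|\le2\sqrt\varepsilon+C\varepsilon^{5/8}$. The constant $2$ is optimal.

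**Corollary 4 (asymptotic Bilu–Linial conjecture).** Every simple graph of maximum degree $d$ has a signed adjacency matrix of norm at most $2\sqrt d+Cd^{3/8}$. It also has one of norm at most $\varrho+Cd^{3/7}$, where $\varrho$ is the spectral radius of its universal cover.

**Theorem 5 (Ramanujan sparsifiers).** For every $\gamma>0$ there is $\varepsilon_0>0$ with the following property. For $0<\varepsilon<\varepsilon_0$, every weighted graph on $n$ vertices with Laplacian $\mathcal L$ has a reweighted subgraph with at most $(2+\gamma)n/\varepsilon^2$ edges and
$$(1-\varepsilon)\mathcal L\preceq\widetilde{\mathcal L}\preceq(1+\varepsilon)\mathcal L .$$

### Previous bounds

The table lists the best upper bounds known to me.

| Problem | Previous bound | This paper |
|---|---|---|
| Weaver | $(2\sqrt2+o(1))\sqrt\varepsilon$ [MSS2] | $(2+o(1))\sqrt\varepsilon$ |
| Two-sided graph signing | $\sqrt{5(d-1)}$ [B2] | $(2+o(1))\sqrt d$ |
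| Sparsifier size | $(4+o(1))n/\varepsilon^2$ [BSS] | $(2+o(1))n/\varepsilon^2$ |
| Matrix Spencer, $m=o(n)$ | $O(\sqrt n)$ [AS, K1] | $(2+o(1))\sqrt n$ |

Bilu and Linial [BL] conjectured the bound $2\sqrt{d-1}$. It holds one-sidedly, hence for bipartite graphs [MSS1], but is false in general in every degree $d\ge3$ [X, B1]. Corollary 4 shows that it is true asymptotically. Regular graphs of large girth show that the constant $2$ is optimal.

The constant in Theorem 5 is also optimal. Srivastava and Trevisan [ST] showed that sparsifiers of expanders of large degree and girth need $(2-o(1))n/\varepsilon^2$ edges.

All results here are existence theorems. I make no claim about running time.

### Method

The potentials, the balanced coordinates of Lemma 6, and the idea of capping the matrix $\Gamma$ in Section 4 come from Kathuria [K1, K2]. Ezeunala and Jiang [EJ] use a related potential. We study a minimizer instead of running a walk, as Reis and Song [RS] do for Spencer's theorem.

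The new step is Lemma 7. We move the coefficients and $Z$ together so that the entire matrix in (1) is unchanged to first order. This requires inverting an operator $I-T$. In a suitable weighted norm, $T$ has few non-negligible singular values. Discarding those directions costs almost nothing, and the remaining second variation is essentially the free one.

## 2. The second variation

We work with real symmetric matrices. The complex case follows from the standard real embedding, which preserves order and doubles dimensions and traces. For real inputs, convexity allows $Z$ in (1) to be real. We use three standard devices.

- **Doubling.** Replacing each $A_i$ by $A_i\oplus(-A_i)$ turns the norm into the largest eigenvalue.
- **Capping.** The matrix $Z_\gamma=(Z^{-1}+\gamma I)^{-1}$ satisfies $Z_\gamma\preceq Z$ and $\|Z_\gamma\|\le1/\gamma$.
- **Soft maximum.** The function $f(Y)=\beta^{-1}\log\operatorname{Tr}e^{\beta Y}$ is smooth and monotone. Its gradient $S$ is positive definite of trace one, and $\lambda_{\max}(Y)\le f(Y)\le\operatorname{Tr}(SY)+\beta^{-1}\log m$.

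Matrices on a subspace $V\subseteq\mathbb R^m$, including their inverses, are extended by zero. For $P\succ0$ on $V$, give the symmetric matrices $\mathrm{Sym}(V)$ the Hilbert norm
$$\|U\|_P=\sqrt{\operatorname{Tr}(PU^2)}=\|P^{1/2}U\|_F=\|UP^{1/2}\|_F .$$
Hilbert–Schmidt norms of operators on $\mathrm{Sym}(V)$ refer to this norm. From now on $c_i=1-y_i^2$.

**Lemma 6.** Let $A_i\in\mathrm{Sym}(V)$ and $\pi_i\ge0$ for $i\in L$, and let $M\in\mathrm{Sym}(\mathbb R^m)$. Let $R_0$ and $R_i$ be linear maps on $\mathrm{Sym}(V)$ that preserve positivity and are self-adjoint for the trace pairing. Put
$$\mathcal F(y,Z)=M+\sum_{i\in L}y_iA_i+Z^{-1}+R_0(Z)+\sum_{i\in L}c_iR_i(Z).$$
Suppose $(y,Z)$ locally minimizes $f(\mathcal F)+\sum c_i\pi_i$, where $Z\succ0$ on $V$ and $y\in(-1,1)^L$ varies in a translate of a subspace $\mathcal U$. Let $S$ be the compression of $\nabla f(\mathcal F)$ to $V$, and define
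$$P=Z^{-1/2}SZ^{-1/2},\qquad D_i=Z^{1/2}A_iZ^{1/2},\qquad T_i(U)=Z^{1/2}R_i(Z^{1/2}UZ^{1/2})Z^{1/2},$$
$$T=T_0+\sum c_iT_i,\qquad P_i=T_i(P),\qquad g_i=\operatorname{Tr}P_i+\pi_i .$$
Then $T(P)=P$, and in particular $\sum c_iP_i\preceq P$. Moreover,
$$\|U\|_P^2-\sum g_ih_i^2-2\sum y_ih_i\operatorname{Tr}(P_iU)\ge0\tag{5}$$
whenever $h\in\mathcal U$ and $U-T(U)=\sum h_i\big(D_i-2y_iT_i(I)\big)$.

*Proof.* Replace $y$ by $y+th$ and $Z$ by $Z^{1/2}(I+tU)Z^{1/2}$. The change in $\mathcal F$ is supported on $V$. After conjugation by $Z^{1/2}$ it equals
$$t\Big[\sum h_i\big(D_i-2y_iT_i(I)\big)-U+T(U)\Big]+t^2\Big[U^2-\sum h_i^2T_i(I)-2\sum y_ih_iT_i(U)\Big]+O(t^3).$$
The differential of $f$ pairs this matrix with $P$. Taking $h=0$ gives $\operatorname{Tr}(P(T(U)-U))=0$ for all $U$, so $T(P)=P$. If the first bracket vanishes, the coefficient of $t^2$ in the objective is the left side of (5). ∎

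**Lemma 7 (counting).** Let $P\succ0$, let $T$ be any linear operator on $\mathrm{Sym}(V)$, and let $0<w\le1$. For $i\in L$, let $|y_i|<1$, $g_i>0$, $P_i\succeq0$ and $F_i\in\mathrm{Sym}(V)$ satisfy
$$\sum c_iP_i\preceq P,\qquad\operatorname{Tr}P_i\le g_i,\qquad\|F_i\|_P\le(1-w)\sqrt{g_i},\qquad\|F_i\|\le w/16 .$$
Suppose (5) holds whenever $U-T(U)=\sum h_iF_i$ and $h$ lies in a given subspace of codimension at most $k$. Then
$$N:=\sum_{i\in L}c_i\le\frac{2k}{w}+\frac{24\|T\|_{HS}^2}{w^3}.$$

*Proof.* Put $t=\|T\|_{HS}$ and substitute $h_i=\sqrt{c_i/g_i}\,\zeta_i$. Define
$$F\zeta=\sum h_iF_i,\qquad (HU)_i=\sqrt{c_i/g_i}\operatorname{Tr}(P_iU),\qquad Y=\operatorname{diag}(y_i).$$
Then $\|F\|_{HS}\le(1-w)\sqrt N$. By Cauchy–Schwarz, $\operatorname{Tr}(P_iU)^2\le g_i\operatorname{Tr}(P_iU^2)$, so $|HU|\le\|U\|_P$.

Write $T=T'+T''$, where $T''$ contains the singular values exceeding $w/2$. Then $\|T'\|\le w/2$, $\|T'\|_{HS}\le t$ and $\operatorname{rank}T''\le4t^2/w^2$. Put $G=(I-T')^{-1}F$, so that
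$$G=F+T'G,\qquad \|G\|_{HS}\le(1-w/2)\sqrt N .$$
Consider the quadratic form on $\mathbb R^L$ given by
$$q(\zeta)=\|G\zeta\|_P^2-\sum c_i\zeta_i^2-2\langle Y\zeta,HG\zeta\rangle .$$

If $T''G\zeta=0$, then $U=G\zeta$ solves $U-T(U)=F\zeta$. Hence $q\ge0$ on a subspace of codimension at most $k+4t^2/w^2$, which bounds its number of negative eigenvalues. Also $2\langle Y\zeta,HG\zeta\rangle\le|Y\zeta|^2+\|G\zeta\|_P^2$ and $c_i+y_i^2=1$, so $q(\zeta)\ge-|\zeta|^2$ for all $\zeta$. Therefore
$$\operatorname{Tr}q\ge-k-4t^2/w^2 .$$

On the other hand, $|(HF)_{ii}|\le c_i\|F_i\|\le c_iw/16$ and $|\operatorname{Tr}(YHT'G)|\le t\sqrt N$. Thus
$$\operatorname{Tr}q\le(1-w/2)^2N-N+\frac{wN}8+2t\sqrt N\le-\frac{wN}2+\frac{8t^2}w .$$
Here we used $(1-w/2)^2\le1-3w/4$ and $2t\sqrt N\le wN/8+8t^2/w$. Comparing the two bounds proves the lemma. ∎

To estimate $\|T\|_{HS}$ we use the following fact. In the Frobenius norm, the map $X\mapsto\sum_aM_aXN_a$ has squared Hilbert–Schmidt norm
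$$\sum_{a,b}\langle M_a,M_b\rangle\langle N_a,N_b\rangle\le\|\mathrm{Gram}(M)\|\sum_a\|N_a\|_F^2 ,\tag{6}$$
where $\|\mathrm{Gram}(M)\|=\sup_{\|X\|_F=1}\sum_a\langle X,M_a\rangle^2$.

## 3. Proof of Theorem 1

For $\theta>0$ put
$$w=\frac{\theta}{4(1+\theta)},\qquad\tau=\frac{w^{3/2}}8,\qquad\delta=\frac{\tau\sqrt\theta}{1+\theta},\qquad\kappa=\theta\delta=\frac{\theta^3}{64(1+\theta)^{5/2}} .$$
Note that $\tau\le w/16$, $\delta\le\tau/2$, $(1+\theta)\delta^2\le\tau^2$ and $(1+\theta)^{-1/2}\le1-2w$.

**Proposition 8.** Let $-B_i\preceq A_i\preceq B_i$ and $R_i(Z)=A_iZA_i+\theta\operatorname{Tr}(B_iZ)B_i$. Let $x\in[-1,1]^n$ and $Z_0\succ0$, and let $\mathcal U\subseteq\mathbb R^n$ have codimension $k$. There are $y\in[-1,1]^n\cap(x+\mathcal U)$ and $L\subseteq[n]$ with $\sum_{i\in L}c_i\le4k/w$ and
$$\sum_i(y_i-x_i)A_i+\kappa\sum_{i\notin L}c_iB_i\preceq M_0:=Z_0^{-1}+\sum_i(1-x_i^2)R_i(Z_0).\tag{7}$$
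In particular, if $k=0$ we may take $L=\emptyset$.

*Proof.* We may discard indices with $B_i=0$. Let $V_L=\sum_{i\in L}\operatorname{ran}B_i$. A *state* is a triple $(L,y,Z)$ with $y\in[-1,1]^n\cap(x+\mathcal U)$, $Z\succ0$ on $V_L$, and $\operatorname{Tr}(B_iZ)\le\delta$ for $i\in L$. Put
$$\mathcal F=\sum_i(y_i-x_i)A_i+Z^{-1}+\sum_{i\in L}c_iR_i(Z)+\kappa\sum_{i\notin L}c_iB_i-M_0 .$$

*Choice of a minimizer.* We use two observations.

- Compressing $Z$ to a subspace decreases $Z^{-1}$, because $v^TZ^{-1}v=\sup_u(2v^Tu-u^TZu)$, with $u$ ranging over the domain of $Z$.
- If $\operatorname{Tr}(B_iZ)\ge\delta$, then $R_i(Z)\succeq\kappa B_i$.

Hence $\mathcal F\preceq0$ at the state given by $L=\{i:\operatorname{Tr}(B_iZ_0)\le\delta\}$, $y=x$, and the compression of $Z_0$.

For each $L$, the constraints bound $Z$, and an upper bound on $f(\mathcal F)$ bounds $Z^{-1}$. So $f(\mathcal F)$ attains its minimum over all states, and there $\mathcal F\preceq(\beta^{-1}\log m)I$. Choose a minimizer with $|L|$ smallest.

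If some $i\in L$ had $c_i=0$ or $\operatorname{Tr}(B_iZ)=\delta$, then deleting $i$ from $L$ and compressing $Z$ would not increase $\mathcal F$. So all these constraints are slack. If $L\ne\emptyset$, Lemma 6 applies with $R_0=0$ and $\pi_i=0$.

*Single coordinates.* Put $E_i=Z^{1/2}B_iZ^{1/2}$ and $b_i=\operatorname{Tr}(PE_i)>0$. Then $\operatorname{Tr}E_i\le\delta$ and $D_i=E_i^{1/2}J_iE_i^{1/2}$ for a symmetric contraction $J_i$. Also
$$T_i(U)=D_iUD_i+\theta\operatorname{Tr}(E_iU)E_i .$$
Since $D_i^2\preceq(\operatorname{Tr}E_i)E_i$, we have $g_i=\operatorname{Tr}(PT_i(I))\ge(1+\theta)\|D_i\|_P^2$, and $g_i>0$. Since $\|T_i(I)\|\le(1+\theta)\delta^2\le\tau^2$, we have $\|T_i(I)\|_P^2\le\tau^2g_i$. Thus $F_i=D_i-2y_iT_i(I)$ satisfies
$$\|F_i\|_P\le(1-2w+2\tau)\sqrt{g_i}\le(1-w)\sqrt{g_i},\qquad\|F_i\|\le\delta+2\tau^2\le w/16 .$$

*The operator $T$.* Write $T(U)=\sum_aK_aUK_a^T$. The $K_a$ are the matrices $\sqrt{c_i}D_i$ and $\sqrt{\theta c_i}\,E_i^{1/2}e_pe_q^TE_i^{1/2}$, for an orthonormal basis $(e_p)$ of $V_L$. With $N=\sum_{i\in L}c_i$,
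$$\sum_a\|K_a\|_F^2\le(1+\theta)\delta^2N .$$
In the variable $X=P^{1/2}U$, the operator $T$ is a restriction of $X\mapsto\sum_aM_aXK_a^T$, where $M_a=P^{1/2}K_aP^{-1/2}$.

For any matrix $X$, put $Y_i=E_i^{1/2}P^{1/2}XP^{-1/2}E_i^{1/2}$. Using $\|AB\|_1\le\|A\|_F\|B\|_F$,
$$\begin{aligned}\sum_a\langle X,M_a\rangle^2&=\sum_ic_i\big(\langle Y_i,J_i\rangle^2+\theta\|Y_i\|_F^2\big)\le(1+\theta)\sum_ic_i\|Y_i\|_1^2\\&\le(1+\theta)\sum_ic_ib_i\operatorname{Tr}\big(XP^{-1/2}E_iP^{-1/2}X^T\big)\le\frac{1+\theta}\theta\|X\|_F^2 .\end{aligned}$$
The last step holds because $\theta\sum_ic_ib_iE_i\preceq T(P)=P$. By (6), $\|T\|_{HS}^2\le\tau^2N$.

Lemma 7 gives $N\le2k/w+3N/8$, so $N\le4k/w$. Finally, let $\beta\to\infty$ along a subsequence on which $L$ is constant and $y$ converges. This gives (7). ∎

*Proof of Theorem 1.* We may assume $\nu>0$, since otherwise only zero matrices need rounding. Apply Proposition 8 with $B_i=|A_i|$, $k=0$ and $Z_0=Z$. This gives $y$ with
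$$\sum(y_i-x_i)A_i+\kappa\sum(1-y_i^2)|A_i|\preceq M_0 .$$
Apply it again starting from $y$, with parameter $\Theta=5000$, for which $\kappa(\Theta)\ge1$. Take $Z_0=\kappa I/((1+\Theta)\rho)$, where $\kappa=\kappa(\theta)$. Since $A_i^2\preceq\rho|A_i|$, we get $y'$ with
$$\sum(y_i'-y_i)A_i+\sum(1-y_i'^2)|A_i|\preceq\frac{(1+\Theta)\rho}\kappa I+\kappa\sum(1-y_i^2)|A_i| .$$
The sign $\chi_i$ nearest to $y_i'$ satisfies $(\chi_i-y_i')A_i\preceq(1-y_i'^2)|A_i|$. Adding these inequalities proves (2).

For (3), double the matrices, take a nearly optimal $Z$ in (1), and cap it with $\gamma=\sqrt\theta\,\nu$. Then (2) gives the bound $\|X_{\rm free}\|+C\sqrt\theta\,\nu+C\rho\theta^{-3}$. Choose $\theta=\min\{1,(\rho/\nu)^{2/7}\}$.

For (4), double and take $Z=I/\sigma$. This gives $2\sigma+2\theta\nu^2/\sigma+C\rho\theta^{-3}$. Choose $\theta=\min\{1,(\rho\sigma/\nu^2)^{1/4}\}$. ∎

## 4. Proof of Theorem 2

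Discard the zero matrices among $A_1,\dots,A_n$, double, and scale so that $\|X_{\rm free}\|=1$. Then $\sum_{i\ge1}A_i^2\preceq I$. Put $\theta=\varepsilon^2/49$ and $A(u)=\sum_{i\ge1}u_iA_i$. We first find $y\in[-1,1]^n$ with
$$\|A_0+A(y)\|\le1+\varepsilon,\qquad\sum_ic_i\le Cm/\theta^4 .\tag{8}$$

*The potential.* Introduce auxiliary vectors $u^1,\dots,u^n\in\mathbb R^n$. Put $\omega_i=c_i+\theta\in[\theta,2]$ and
$$R=(1+\theta)\sum_i\omega_iA(u^i)ZA(u^i),\qquad\pi_i=\frac{1+\theta}m|u^i-e_i|^2 .$$
Minimize, over $y\in[-1,1]^n$, $Z\succ0$ and the $u^i$, the function
$$f\Big(A_0+A(y)+Z^{-1}+R+\frac\theta m(\operatorname{Tr}Z)I\Big)+\sum_i\omega_i\pi_i .$$
Its sublevel sets are compact. Test it at $y=0$, $u^i=e_i$, and a nearly optimal $Z$ from (1) capped with $\gamma=\sqrt\theta$. For large $\beta$, this shows that the minimum is at most $1+7\sqrt\theta=1+\varepsilon\le2$.

By doubling, $\lambda_{\max}(A_0+A(y))=\|A_0+A(y)\|$. So a minimizer satisfies the first part of (8), as well as $R\preceq4I$ and $\sum\omega_i\pi_i\le2$.

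Apply Lemma 6 to the indices with $c_i>0$, absorbing the other terms into $M$ and $R_0$. We use its notation for all indices. Put $D(u)=Z^{1/2}A(u)Z^{1/2}$ and $D_i'=D(u^i)$. Then
$$T_i(U)=(1+\theta)D_i'UD_i',\qquad T(U)=\sum_i\omega_iT_i(U)+\frac\theta m\operatorname{Tr}(ZU)Z .$$
Define $\Gamma\succeq0$ by $u^T\Gamma u=\|D(u)\|_P^2$, and put $K=(I+m\Gamma)^{-1}$. Stationarity in $u^i$ gives $u^i=Ke_i$, and hence
$$g_i=(1+\theta)(\Gamma K)_{ii}>0 .$$
Since $\sum\omega_ig_i=\operatorname{Tr}(SR)+\sum\omega_i\pi_i\le6$, we have $\operatorname{Tr}(\Gamma K)\le6/\theta$.

*The operator $T$.* From $T(P)=P$ and $\operatorname{Tr}(ZP)=1$ we get $P\succeq(\theta/m)Z$. Equivalently, $Z^{1/2}P^{-1}Z^{1/2}\preceq(m/\theta)I$. It also follows that $\operatorname{Tr}Z^2\le m/\theta$.

With $X=UP^{1/2}$ and $a_i=(1+\theta)\omega_i\le4$,
$$P^{1/2}\sum_i\omega_iT_i(U)=\sum_i\big(\sqrt{a_i}P^{1/2}D_i'\big)\,X\,\big(\sqrt{a_i}P^{-1/2}D_i'\big).$$
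The Gram matrix of the left factors has norm at most $4\|K\Gamma K\|\le1/m$. The squared Frobenius norms of the right factors sum to $\operatorname{Tr}(Z^{1/2}P^{-1}Z^{1/2}R)\le4m^2/\theta$. By (6), this part of $T$ has squared Hilbert–Schmidt norm at most $4m/\theta$.

The remaining rank-one part has squared norm at most
$$\frac{\theta^2}{m^2}\operatorname{Tr}(ZP^{-1}Z)\operatorname{Tr}(PZ^2)\le\frac\theta m(\operatorname{Tr}Z)\|Z\|\le\sqrt m .$$
Thus $\|T\|_{HS}^2\le Cm/\theta$.

*Single coordinates.* Let $\Pi$ be the spectral projection of $\Gamma$ for $[0,\theta/(2m)]$. Each larger eigenvalue contributes at least $\theta/(3m)$ to $\operatorname{Tr}(\Gamma K)$. So $\Pi$ has corank $k\le18m/\theta^2$. Put $\widetilde D_i=D(\Pi e_i)$ and, in this section, $w=\theta/16$. Then
$$\|\widetilde D_i\|_P^2=(\Gamma\Pi)_{ii}\le\frac{1+\theta/2}{1+\theta}\,g_i\le(1-2w)^2g_i .$$

Diagonalizing $P$ shows that $\|D\|_F^2\le\operatorname{Tr}(P^{-1}DPD)$ for symmetric $D$. So $T(P)=P$ gives $\sum_i\|D_i'\|_F^2\le m/\theta$. Since $\Pi\preceq4K^2$, also $\sum_i\|\widetilde D_i\|_F^2\le4m/\theta$. Hence all but $Cm/\theta^3$ indices satisfy $\|D_i'\|,\|\widetilde D_i\|\le w/32$.

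Let $L$ consist of the indices with this property and with $c_i>0$. For $i\in L$ we have $\|T_i(I)\|\le2(w/32)^2$ and $\|T_i(I)\|_P^2\le\|T_i(I)\|g_i$. So $F_i=\widetilde D_i-2y_iT_i(I)$ meets the hypotheses of Lemma 7.

For $h\in\mathbb R^L\cap\operatorname{ran}\Pi$ we have $\sum h_i\widetilde D_i=\sum h_iD_i$, so Lemma 6 supplies (5). Lemma 7 gives $\sum_{i\in L}c_i\le Cm/\theta^4$. Adding the exceptional indices proves (8).

*Final rounding.* We use the Matrix Spencer theorem [AS, K1]: any $r\ge m$ symmetric contractions of order $m$ have a signed sum of norm at most $C\sqrt r$.

Write $y_i=\eta_i(1-2t_i)$, where $\eta_i$ is the nearest sign. Then $t_i\ge0$ and $\sum t_i\le N:=Cm/\theta^4$. With arbitrarily small error, round the $t_i$ down to multiples of $2^{-J}$.

Now use the usual dyadic rounding for $j=J,\dots,1$. At most $2^jN$ indices have $2^jt_i$ odd. Sign their matrices $\eta_iA_i$ by Matrix Spencer, padding with zeros if necessary, and change these $t_i$ by $\pm2^{-j}$ accordingly. Reversing all the signs if needed, $\sum t_i$ does not increase.

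At the end every $t_i\in\{0,1\}$. The total error is at most $C\sum_j2^{-j}\sqrt{2^jN}\max_i\|A_i\|$, which is $O(\varepsilon^{-4}\sqrt m\max_i\|A_i\|)$. ∎

## 5. Weaver's problem and graph signings

*Proof of Corollary 3.* Apply (4) with $\nu=\sigma\le\sqrt\varepsilon$ and $\rho\le\varepsilon$.

I claim no novelty for the lower bound. A preprint titled *Two standard deviations are necessary for the Kadison–Singer problem* is cited in [V]. I have not seen it, so here is a proof.

Fix $0<\alpha<1/2$ and $b<2\sqrt{\alpha(1-\alpha)}$. Let $W$ consist of the first $m=\lfloor\alpha n\rfloor$ rows of a Haar matrix in $SO(n)$. Its columns satisfy $\sum v_iv_i^T=I$, and $\max|v_i|^2\to\alpha$ in probability.

Let $\Sigma$ be a diagonal sign matrix with a fraction $p$ of positive entries. By symmetry assume $p\ge1/2$. Wachter's theorem [W] gives the limiting spectral law of $W\frac{I+\Sigma}2W^T$ when $p$ converges. The top of its support is $(\sqrt{p(1-\alpha)}+\sqrt{\alpha(1-p)})^2$ if $p+\alpha\le1$, and is $1$ otherwise. This is at least $\frac12+\sqrt{\alpha(1-\alpha)}$.

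Let $\phi$ be $m^{-1/2}$ times the Frobenius distance from $W\Sigma W^T$ to $\{Y:Y\preceq bI\}$. Passing to subsequences shows that $\mathbb E\phi\ge c>0$ for large $n$, uniformly in $\Sigma$. The function $\phi$ is $2m^{-1/2}$-Lipschitz. An $\ell$-Lipschitz function on $SO(n)$ deviates from its mean by $t$ with probability at most $2e^{-c'nt^2/\ell^2}$ [M]. So $\mathbb P(\phi=0)\le2e^{-c''n^2}$.

A union bound shows that, with high probability, every signing has norm greater than $b$. Let $\alpha\uparrow\varepsilon$ to get the lower bound $2\sqrt{\varepsilon(1-\varepsilon)}$ for $\varepsilon\le1/2$. ∎

*Proof of Corollary 4.* For $A_{uv}=e_ue_v^T+e_ve_u^T$ we have $\sigma^2=d$, $\nu^2=2d$ and $\rho=2$. The first bound is (4).

For the second, let $\gamma=2d^{1/6}$ and $\lambda=\varrho+\gamma$. Let $g_u$ be the diagonal entry, at a lift of $u$, of the resolvent of the universal cover at $\lambda$. Let $g_{v\to u}$ be the corresponding entry at $v$ after deleting the lifted edge $uv$. All these numbers lie in $(0,1/\gamma]$. Schur complements give
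$$1/g_u=\lambda-\sum_{v\sim u}g_{v\to u},\qquad1/g_v=1/g_{v\to u}-g_{u\to v}.$$
Hence $1/g_u+\sum_{v\sim u}g_v\le\lambda/(1-\gamma^{-2})$. Taking $Z=\operatorname{diag}(g_u)$ in (1) for $\pm X_{\rm free}$ gives $\|X_{\rm free}\|\le\varrho+Cd^{1/6}$. Now apply (3). ∎

## 6. Proof of Theorem 5

In this section $n$ is the number of vertices and $w_e$ are the edge weights. Work on the range of $\mathcal L$, which has dimension at most $n$. Put $\mathbf p_u=\mathcal L^{+/2}e_u$ and $v_e=\sqrt{w_e}(\mathbf p_u-\mathbf p_{u'})$ for $e=uu'$. Then $\sum_ev_ev_e^T=I$.

For an expander of large degree, half the variance of $v_ev_e^T$ comes from vertex degrees, and $n$ linear equations hold the degrees fixed. The next lemma supplies a substitute for degrees in an arbitrary graph.

**Lemma 9.** For each $\xi\in(0,1)$ there is $K=K(\xi)$ with the following property. There are an orthogonal projection $\Pi$ of rank at most $\xi n$ and vectors $a_e,b_e,r_e\in\ker\Pi$ such that $v_e=a_e+b_e+\Pi v_e+r_e$ and:

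1. all the $a_e$ and $b_e$ lie on at most $Kn$ lines through the origin;
2. $\sum_e|a_e^TYb_e|\le\xi n\|Y\|$ for every matrix $Y$;
3. $\sum_er_er_e^T\preceq\xi I$ and $\sum_e(a_ea_e^T+b_eb_e^T)\preceq(1+\xi)I$.

*Proof.* Let $D\ge8$ be a large integer. In the point set $\{\mathbf p_u\}$ choose nested subsets $\mathcal N_{j+1}\subseteq\mathcal N_j$ for $j\in\mathbb Z$, with $\mathcal N_j$ maximal subject to pairwise distances exceeding $D^j$. Let $\pi_j$ send each point to a nearest point of $\mathcal N_j$; it moves points by at most $D^j$. Some residue class $J$ modulo $D$ satisfies
$$\sum_{j\in J}|\mathcal N_j\setminus\mathcal N_{j+1}|\le n/D .$$

*A first decomposition.* For $e=uu'$, take $j\in J$ with $D^{j-D}\le|\mathbf p_u-\mathbf p_{u'}|<D^j$. Put $z=\pi_{j-D-1}\mathbf p_u$, $z'=\pi_{j-D-1}\mathbf p_{u'}$, and
$$a_e=\sqrt{w_e}(z-\pi_jz),\qquad b_e=-\sqrt{w_e}(z'-\pi_jz').$$
Then $|a_e|,|b_e|\le D^D|v_e|$. The vector $v_e-a_e-b_e$ is within $2|v_e|/D$ of $\sqrt{w_e}(\pi_jz-\pi_jz')$, and $|\pi_jz-\pi_jz'|\le4D^j$.

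Call two distinct points of $\mathcal N_j$ *close* if their distance is at most $4D^j$. Points of $\mathcal N_{j+1}$ are more than $8D^j$ apart. So every close pair meets $\mathcal N_j\setminus\mathcal N_{j+1}$, and each point of that set is close to at most one point of $\mathcal N_{j+1}$. The differences of close pairs, over all $j\in J$, therefore span a space of dimension at most $2n/D$.

There are at most $2n$ pairs $s=(z,j)$ with $j\in J$ and $z\in\mathcal N_{j-D-1}\setminus\mathcal N_j$. Let $\phi_s$ be the unit vector along $z-\pi_jz$. Let $Q$ project onto the orthogonal complement of the close differences and of the eigenvectors of $\sum_s\phi_s\phi_s^T$ with eigenvalue above $D$. Its corank is at most $4n/D$, so
$$\sum_e|v_e-Q(a_e+b_e)|^2\le4n/D+4n/D^2\le5n/D .\tag{9}$$

*Removing correlations.* If $a_e,b_e\ne0$, the edge has a type $(s,t)$, with $s=(z,j)$ and $t=(z',j)$. Let $W_{st}$ be the sum of $|a_e||b_e|$ over edges of that type. Then $\sum W_{st}\le D^{2D}n$.

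For types with $W_{st}>D^{-2D-3}$, replace $(a_e,b_e)$ by $(a_e+b_e,0)$. The vectors $a_e+b_e$ of one type are collinear, so this adds at most $D^{4D+3}n$ lines. Now replace all $a_e,b_e$ by $Qa_e,Qb_e$. Cauchy–Schwarz over the remaining types gives
$$\sum_e|a_e^TYb_e|\le(D^{-3}n)^{1/2}\Big(\sum_{s,t}(\phi_s^TQYQ\phi_t)^2\Big)^{1/2}\le\frac{2n}D\|Y\| .\tag{10}$$

*Passing to operator norms.* Put $r_e=v_e-a_e-b_e$. By (9) and (10), the matrices $\sum r_er_e^T$ and $\sum(a_eb_e^T+b_ea_e^T)$ have trace norm at most $5n/D$. Let $\Pi$ project onto the span of their eigenvectors with eigenvalues of modulus above $D^{-1/2}$. Its rank is at most $10n/\sqrt D$. As quadratic forms on $\ker\Pi$,
$$\sum(a_ea_e^T+b_eb_e^T)=\sum(v_e-r_e)(v_e-r_e)^T-\sum(a_eb_e^T+b_ea_e^T)\preceq\big((1+D^{-1/4})^2+D^{-1/2}\big)I .$$
Project $a_e,b_e,r_e$ onto $\ker\Pi$, and take $D$ large in terms of $\xi$. ∎

Put $a_e'=a_e+\Pi v_e$, $b_e'=b_e+\Pi v_e$ and
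$$\eta_e(Z)=(a_e^TZa_e)\,b_e'b_e'^T+(b_e^TZb_e)\,a_e'a_e'^T .$$
The matrix $\sum(a_e+b_e)(\Pi v_e)^T=-\sum r_e(\Pi v_e)^T$ has norm at most $\sqrt\xi$. Hence
$$\sum_e(a_e'a_e'^T+b_e'b_e'^T)\preceq(1+\xi)(I-\Pi)+2\Pi+2\sqrt\xi\,I\preceq2(1+\sqrt\xi)I .\tag{11}$$

**Lemma 10.** There are $p_e>0$ and $Z\succ0$ with
$$Z^{-1}+\sum_e\eta_e(Z)/p_e\preceq I,\qquad\sum_ep_e\le(2+C\xi^{1/4})n .$$

*Proof.* For small $\iota>0$, let $\eta_e^\iota(Z)=\eta_e(Z)+\iota(\operatorname{Tr}Z)I$ and $\mathcal F=Z^{-1}+\sum\eta_e^\iota(Z)/p_e$. The function $\Phi=\sum p_e+4nf(\mathcal F)$ has compact sublevel sets. At a minimizer $(p,Z)$, put $S=4n\nabla f(\mathcal F)$ and
$$\psi(Y)=\operatorname{Tr}(SY^{-1})+2\sum_e\sqrt{\operatorname{Tr}(S\eta_e^\iota(Y))}\qquad(Y\succ0).$$
Stationarity gives $p_e^2=\operatorname{Tr}(S\eta_e^\iota(Z))$ and $\nabla\psi(Z)=0$. Also $\Phi\le\psi(Z)+4n\beta^{-1}\log n$.

Along a curve $Y=Z^{1/2}e^{tU}Z^{1/2}$, each trace in $\psi$ is a positive combination of exponentials in $t$, hence log-convex. So $\psi$ is convex along these curves. They reach every $Y\succ0$, so $Z$ minimizes $\psi$.

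Let $Q$ project onto $S^{1/2}\operatorname{ran}\Pi$. Put $S_2=S^{1/2}QS^{1/2}$ and $S_1=S-S_2$, so that $S_1\Pi=0$. Test $\psi$ at $Y=(S_1+\sqrt\xi S_2)/2$. First, $\operatorname{Tr}(SY^{-1})\le2(1+\sqrt\xi)n$.

Next, for each edge put $\alpha=a_e^TS_1a_e$, $\alpha'=a_e'^TS_2a_e'$, $\zeta=b_e^TS_1b_e$ and $\zeta'=b_e'^TS_2b_e'$. Then
$$\operatorname{Tr}\big(S\eta_e(S_1/2)\big)=\alpha\zeta+\tfrac12(\alpha\zeta'+\alpha'\zeta)\le\tfrac14\Big(\alpha+\zeta+\frac{\alpha'+\zeta'}2\Big)^2 .$$
By Lemma 9(3) and (11),
$$2\sum_e\sqrt{\operatorname{Tr}(S\eta_e(S_1/2))}\le(1+\sqrt\xi)\operatorname{Tr}S .$$
The same two bounds and AM–GM give $\sum_e\sqrt{\operatorname{Tr}(S\eta_e(S))}\le C\operatorname{Tr}S$. So the part $\sqrt\xi S_2/2$ of $Y$ adds at most $C\xi^{1/4}\operatorname{Tr}S$.

Since $\operatorname{Tr}S=4n$, we get $\Phi\le(6+C\xi^{1/4})n$ for small $\iota$ and large $\beta$. With $\lambda=\lambda_{\max}(\mathcal F)$, AM–GM gives
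$$\Phi\ge\sum p_e+2n\lambda+2n\lambda\ge3\Big(4n^2\lambda^2\sum p_e\Big)^{1/3}.$$
Hence $\lambda^2\sum p_e\le(2+C\xi^{1/4})n$. Replace $(p,Z)$ by $(\lambda^2p,\lambda Z)$, which divides $\mathcal F$ by $\lambda$. ∎

*Proof of Theorem 5.* Fix a small $\gamma$. It suffices to obtain error $(1+O(\gamma))\varepsilon$ with $(2+O(\gamma))n/\varepsilon^2$ edges, for all small $\varepsilon$. By [BSS], at the cost of an error $\gamma\varepsilon$, we may assume the graph has $O(n/(\gamma\varepsilon)^2)$ edges.

*Sampling rates.* Apply Lemmas 9 and 10 with $\xi=\gamma^4$, and cap $Z$ so that $\|Z\|\le1/\gamma$. Define
$$A_e=v_ev_e^T-a_ea_e^T-b_eb_e^T,\qquad B_e=v_ev_e^T+a_ea_e^T+b_eb_e^T,\qquad z_e=\Pi v_e+r_e,$$
$$q_e=p_e+\gamma\operatorname{Tr}B_e+\gamma^{-1}|a_e^TZb_e|+\gamma^{-3}|z_e|^2+\gamma^3\varepsilon^2 .$$
We have $\sum B_e\preceq3I$ and $\sum|z_e|^2\le2\xi n$. With Lemma 9(2), this gives $\sum q_e\le(2+O(\gamma))n$.

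Write $A_e=(b_e'a_e^T+a_e'b_e^T)+r_e(a_e+b_e)^T+v_ez_e^T$. By Cauchy–Schwarz,
$$A_eZA_e\preceq(1+\gamma)\Big[\eta_e(Z)+|a_e^TZb_e|\,(a_e'a_e'^T+b_e'b_e'^T)\Big]+\frac4{\gamma^2}\Big[2(\operatorname{Tr}B_e)\,r_er_e^T+|z_e|^2v_ev_e^T\Big].$$
Divide by $q_e$ and sum, bounding each term with the matching summand of $q_e$. With $\theta=\gamma^3$, we obtain
$$Z^{-1}+\sum_e\frac{A_eZA_e+2\theta\operatorname{Tr}(B_eZ)B_e}{q_e}\preceq(1+O(\gamma))I .\tag{12}$$

*Main rounding.* Put $t_e=q_e/\varepsilon^2$ and $\mu_e=1/t_e$. For $y_e\in[-1,1]$, let $t_e(y)=\lfloor t_e\rfloor+(1+y_e)/2$, and choose $x$ with $t_e(x)=t_e$. Multiplying each edge weight by $\mu_et_e(y)$ gives the normalized Laplacian
$$I+\tfrac12\sum_e(y_e-x_e)\mu_ev_ev_e^T .$$
Let $\mathcal U$ be the space of $h$ with
$$\sum_eh_e=0,\qquad\sum_eh_e\mu_e(a_ea_e^T+b_eb_e^T)=0 .$$
By Lemma 9(1), its codimension is at most $Kn+1$.

Apply Proposition 8 to the matrices $\frac{\mu_e}2(A_e\oplus-A_e)$, with majorants $\frac{\mu_e}2(B_e\oplus B_e)$ and $Z_0=(Z\oplus Z)/\varepsilon$. Since $1-x_e^2\le4t_e$, inequality (12) gives $M_0\preceq(1+O(\gamma))\varepsilon I$. The two blocks of (7) yield $y$ and $L$ with $\sum t_e(y)=\sum t_e$ and
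$$\Big\|\tfrac12\sum_e(y_e-x_e)\mu_ev_ev_e^T\Big\|\le(1+O(\gamma))\varepsilon,\qquad\sum_{e\notin L}c_e\mu_eB_e\preceq O_\gamma(\varepsilon)I,\qquad\sum_{e\in L}c_e=O_\gamma(n).$$

*The remaining fractional edges.* Leave unchanged the $O_\gamma(n/\varepsilon)$ edges of $L_0=\{e\in L:c_e>\varepsilon\}$. Since $\mu_e\le\gamma^{-3}$,
$$\sum_{e\notin L_0}c_e\mu_ev_ev_e^T\preceq O_\gamma(\varepsilon)I .$$
Round the $y_e$ with $e\notin L_0$ to signs using (3), applied with $A_0=0$ to the matrices $\mu_ev_ev_e^T\oplus(\varepsilon^3/n)$. Here $\rho=O_\gamma(\varepsilon^2)$. Since there are $O_\gamma(n/\varepsilon^2)$ edges, also $\nu^2=O_\gamma(\varepsilon^3)$.

The first block shows that the normalized Laplacian changes by $O_\gamma(\varepsilon^{3/2})$. The second shows that $\sum t_e(y)$ changes by $O_\gamma(n\varepsilon^{-3/2})$.

Every $t_e(y)$ with $e\notin L_0$ is now a nonnegative integer. So the number of edges of nonzero weight is at most
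$$\sum_et_e(y)+|L_0|\le(2+O(\gamma))\frac n{\varepsilon^2}+O_\gamma\big(n\varepsilon^{-3/2}\big).$$
Taking $\varepsilon$ small in terms of $\gamma$ completes the proof. ∎
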